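\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{titlesec}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\titleformat*{\subsection}{\itshape\mdseries}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sF}{\mathscr F}
\newcommand{\sW}{\mathscr W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\oo}{\mathfrak o}
\newcommand{\dd}{\mathrm d}
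\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\coker}{coker}
\title{Deformation quantisation and the moduli of complex Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a smooth Lagrangian in a projective hyperkähler variety $X$, and suppose that $K_L$ has a square root up to a rational class from $X$. We show that the Donagi--Markman integrable system of $L$ always extends to a Lagrangian fibration of a projective symplectic variety, whose base is the normalised component of the Chow variety containing $L$. This component is therefore of Calabi--Yau type, and is finitely covered by a product of an abelian variety and Fano varieties. The proof quantises a compact moduli space of sheaves on $X$ and needs no description of the degenerations of $L$.
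\end{abstract}

\subsection{Introduction.}

Let $(X,\sigma)$ be a projective hyperkähler variety of dimension $2n$, and let $i:L\to X$ be a smooth Lagrangian with $g=h^{1,0}(L)>0$. The normal bundle of $L$ is $\Omega^1_L$, and by Voisin \cite{Vo} and Ran \cite{Ra}, $L$ moves in a smooth family of dimension $g$. Take the closure of this family in the Chow variety of $X$ and normalise it. We call the resulting projective variety $B$ the \emph{cycle space} of $L$. Over a dense open subset $B^\circ\subset B$, the Albanese varieties of the Lagrangians $L_b$ form an abelian scheme
$$\cJ\longrightarrow B^\circ .$$
Donagi and Markman \cite{DM} discovered that this family, like the isogenous family of Picard varieties, carries a symplectic form $\Omega$ for which the fibres are Lagrangian.

When $X$ is a K3 surface, $B$ is the linear system $|L|$ and $\cJ$ is an open subset of a Beauville--Mukai system. For $n\ge2$ the general theory is local. Mladenov \cite{Ml1} proves that $\mathrm{RHom}(i_*K_L^{1/2},i_*K_L^{1/2})$ is a formal differential graded algebra with cohomology $H^*(L,\C)$, which determines the moduli of sheaves on $X$ near this point. The limits of the $L_b$, however, can be reducible and non-reduced, and there the usual reasons for a moduli space of sheaves to be smooth or symplectic are missing. We show that the global picture for K3 surfaces nevertheless persists in every dimension.

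Since $L$ has half the dimension of $X$, it is natural to allow double points.

\begin{definition}\label{def}
A \emph{Lagrangian} in $X$ is an unramified morphism $i:L\to X$ from a smooth connected projective $n$-fold such that $i^*\sigma=0$ and the double locus $\{x\in L: i^{-1}(i(x))\neq\{x\}\}$ has codimension at least $2$ in $L$. It is \emph{relatively orientable} if there are a line bundle $\mathscr M$ on $L$ and a class $\gamma\in\NS(X)_\Q$ with
\begin{equation}\label{orient}
c_1(\mathscr M)=\tfrac12c_1(K_L)+i^*\gamma\quad\text{in }H^2(L,\Q).
\end{equation}
\end{definition}

Condition \eqref{orient} holds if $K_L$ has a square root, which is the hypothesis of \cite{Ml1}. It also holds if $c_1(K_L)$ is the restriction of a rational class on $X$, and so for all the atomic Lagrangians of \cite{Be,Ma}.

\begin{theorem}\label{main}
Let $L$ be a relatively orientable Lagrangian in a projective hyperkähler variety $X$, with cycle space $B$. There are a projective symplectic variety $M$ with $\Q$-factorial terminal singularities and a Lagrangian fibration $M\to B$ whose restriction to $B^\circ$ is $(\cJ,\Omega)$. The same holds for the family of Picard varieties $\Pic^0(L_b)$.
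\end{theorem}

The base is $B$ itself, with no birational modification. The theorem therefore controls the singularities of the cycle space as well as its global geometry.

\begin{theorem}\label{cycle}
Let $L$ and $B$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item There is an effective $\Q$-divisor $\Delta$ such that $(B,\Delta)$ is klt and $K_B+\Delta\sim_\Q0$.
\item There is a finite surjective morphism $B_0\times B_1\times\dots\times B_m\to B$, where $B_0$ is an abelian variety and $B_1,\dots,B_m$ are $\Q$-factorial klt Fano varieties of Picard number one.
\item Suppose that no non-zero class in $H^1(L_b,\Q)$ has a finite monodromy orbit, or that the period map of $H^1(L_b)$ is generically finite. Then $B_0$ is a point, $B$ is rationally connected, and all the cycles parametrised by $B$ have the same class in $\mathrm{CH}^n(X)$.
\end{enumerate}
\end{theorem}

Write $T(X)\subset H^2(X,\Q)$ for the transcendental Hodge structure.

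\begin{theorem}\label{irred}
In the setting of Theorem~\ref{main}, suppose that the monodromy group of $H^1(L_b,\Q)$ is infinite. Then there is an irreducible symplectic variety $M_1$ of dimension at most $2g$, admitting a Lagrangian fibration, such that $T(X)$ embeds in $H^2(M_1,\Q)$ and
$$b_2(M_1)\ge \dim T(X)+2.$$
If moreover the very general $\Alb(L_b)$ is simple, then one can take $M_1=M$, and $B$ is itself a $\Q$-factorial klt Fano variety of Picard number one.
\end{theorem}

In particular, when $X$ has Picard number one, every such Lagrangian produces an irreducible symplectic variety whose second Betti number exceeds that of $X$.

\begin{remark}
The hypothesis on the double locus cannot be dropped, see Example~\ref{sextic}. We do not know whether relative orientability can be. We do not claim that $M$ is smooth, or that it is a moduli space of sheaves on $X$.
\end{remark}

\subsection{Method of proof.}

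The main point is that $\Omega$ does not degenerate over any divisor of $B$. This will follow once we know that the Hamiltonian vector field of every local function on $B$ is regular on the Néron model of $\cJ$.

We quantise $X$, and with it a projective moduli scheme $Q$ of sheaves with a section. An open subset $U\subset Q$ parametrises the Lagrangians $L_b$ together with a divisor of class \eqref{orient}. By the theorem of D'Agnolo and Schapira \cite{DS}, the quantised moduli space is flat over $\C[\![\hbar]\!]$ along $U$. The projection $U\to B^\circ$ does not deform with it. Indeed, quantising a line bundle on $L_b$ to first order involves choosing a connection, and this cannot be done holomorphically over $\Pic^0(L_b)$. We find that the obstruction to lifting a function on $B^\circ$ is exactly its Hamiltonian vector field.

It remains to see that this obstruction has no poles. For functions pulled back from the Chow variety this is immediate. The difficulty is that the normalisation $B$ may have more functions, as happens at a cusp. Theorem~\ref{key} deals with these for an arbitrary proper flat deformation. A pole of order $k$ in the obstruction to lifting a function forces a pole of order $k+1$ in the obstruction to lifting a certain class with values in the canonical bundle. Hodge theory on a semistable model shows that the latter pole is at most simple.

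\subsection{Context.}

The use of deformation quantisation to prove statements about coherent sheaves on Lagrangians is taken from Mladenov \cite{Ml1}, who treats cleanly intersecting collections of smooth Lagrangians in \cite{Ml2}. We apply it to a whole moduli space instead of a single $\Ext$ algebra. The resulting deformation is an analogue of Simpson's space of $\lambda$-connections \cite{Si}.

Markman \cite[\S7.4]{Ma} proposed to find new symplectic varieties by compactifying the Donagi--Markman system; see \cite{BMS} for a survey. This has been carried out for particular families. Laza, Saccà and Voisin \cite{LSV} treat the Fano surfaces of the hyperplane sections of a cubic fourfold, and Bottini \cite{Bo} approaches this example through atomic sheaves. Liu, Liu and Xu \cite{LLX} treat the cubic fivefolds containing a fixed cubic fourfold, and obtain an irreducible symplectic variety with $b_2\ge24$. The last assertion of Theorem~\ref{irred} follows their irreducibility criterion.

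The closest general result is due to Saccà \cite{Sa}. She shows that the minimal model program produces a symplectic compactification, \emph{provided} that the fibration has already been extended symplectically over every codimension one point of a projective base. Our contribution is that this proviso holds for the cycle space of every relatively orientable Lagrangian. The final step in the proof of Theorem~\ref{main} is her argument.

Motivated by conjectures of Voisin, Bai \cite{Ba} studies whether the members of a Lagrangian family are rationally equivalent. He proves that their Abel--Jacobi invariants agree under a hypothesis of maximal variation, and gives families on generalised Kummer varieties where they do not. For relatively orientable Lagrangians, Theorem~\ref{cycle} gives rational equivalence itself, and shows that any failure comes from the factor $B_0$.

Theorem~\ref{key} was suggested by Neeman's bound on the Ueda type of a divisor in a compact Kähler manifold \cite{Ne}. Its proof uses the base change argument of Du Bois and Jarraud \cite{DJ} and the cyclic covering method of \cite{Ko,EV}.

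\subsection{Plan of paper.}

In \S\ref{s1} we prove that the obstruction to lifting functions is regular in codimension one. In \S\ref{s2} we choose a DQ-algebra on $X$ and construct the moduli space of quantised stable pairs. In \S\ref{s3} we apply these results to Lagrangians and prove the three theorems above.

\subsection{Conventions.}

We work over $\C$ and put $R=\C[\![\hbar]\!]$ and $R_k=R/\hbar^k$. A hyperkähler variety is smooth and simply connected, with $H^0(\Omega^2_X)$ spanned by a symplectic form. A symplectic variety is a normal variety with a symplectic form on its smooth locus which extends holomorphically to a resolution. It is irreducible symplectic if it is projective and this form generates the algebra of reflexive forms on every quasi-étale cover; such varieties are called primitive in \cite{Sw}. We write $\pm$ for signs that depend only on conventions and dimensions.

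\section{Lifting functions in a proper deformation}\label{s1}

This section contains no symplectic geometry. We state the regularity theorem, prove it with the help of two lemmas on canonical bundles, and then rephrase it in terms of Néron models.

\subsection{The obstruction.}\label{setup}

Fix the following data.
\begin{enumerate}
\item A formal scheme $\mathfrak N$, flat and topologically of finite type over $R$, whose special fibre $N$ is projective, and a morphism of schemes $\rho:N\to\PP^r$.
\item A normal projective variety $B$ of dimension $g\ge1$, a finite morphism $\nu:B\to\PP^r$, and a smooth dense open subset $B^\circ\subset B$.
\item A connected open subscheme $U\subset N$ and a smooth projective surjection $\pi:U\to B^\circ$ of relative dimension $\ell\ge1$, such that $\rho|_U=\nu\circ\pi$.
\end{enumerate}
The scheme $N$ may be reducible and non-reduced, and the fibres of $\pi$ need not be connected. The reduction of $\mathfrak N$ modulo $\hbar^2$ restricts to a first order deformation $U_2$ of $U$, with Kodaira--Spencer class $\kappa\in H^1(U,T_U)$. For a local function $f$ on $B^\circ$, the obstruction to lifting $\pi^*f$ to $U_2$ is
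$$\xi(f)=\kappa(\pi^*f)\in R^1\pi_*\OO_U .$$
Thus $\xi$ is a derivation from $K=\C(B)$ to $H^1(U_K,\OO)$.

\begin{theorem}\label{key}
There is a smooth projective compactification $Y$ of $U$, with a morphism $Y\to B$ extending $\pi$, which has the following property. For every prime divisor $D\subset B$, with local ring $\oo=\OO_{B,D}$, we have
$$\xi(\oo)\subset H_\oo:=\operatorname{im}\big(H^1(Y_\oo,\OO)\to H^1(U_K,\OO)\big).$$
\end{theorem}

\subsection{Two lemmas on canonical bundles.}

\begin{lemma}\label{lift}
Let $t$ be a proper holomorphic map from a complex manifold $\mathcal Y$ to a disc, such that $Z=\{t=0\}$ is a reduced divisor with simple normal crossings. Put $Z_a=\{t^a=0\}$ and $\omega=\omega_{\mathcal Y}$. Suppose that $Z_e$ is projective, and let $\rho:Z_e\to\PP^r$ be a morphism. Then
$$R^q\rho_*(\omega|_{Z_e})\longrightarrow R^q\rho_*(\omega|_Z)$$
is surjective for every $q$.
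\end{lemma}

\begin{proof}
Put $\mathscr H=\rho^*\OO(1)$. By Serre's theorems it suffices to show that
\begin{equation}\label{surj}
H^q(Z_e,\omega\otimes\mathscr H^k)\longrightarrow H^q(Z,\omega\otimes\mathscr H^k)
\end{equation}
is surjective for all $k>0$.

A general form of degree $2k$ on $\PP^r$ defines a double cover $Z'_e=\Spec(\OO_{Z_e}\oplus\mathscr H^{-k})$. By Bertini's theorem on the strata of $Z$, its reduction $Z'$ modulo $t$ has simple normal crossings. Hence $H^j(Z',\C)\to H^j(Z',\OO_{Z'})$ is surjective, by Hodge theory. This map factors through $H^j(Z'_e,\OO_{Z'_e})$. Passing to a direct summand, we see that $H^j(Z_e,\mathscr H^{-k})\to H^j(Z,\mathscr H^{-k})$ is surjective for all $j$.

The same is then true with $Z_a$ in place of $Z_e$, for $a\le e$. The sequences
$$0\to\OO_{Z_{a-1}}\xrightarrow{\ t\ }\OO_{Z_a}\to\OO_Z\to0$$
now give $h^j(Z_e,\mathscr H^{-k})=e\,h^j(Z,\mathscr H^{-k})$. As $Z_e$ and $Z$ are principal divisors in $\mathcal Y$, their dualising sheaves are the restrictions of $\omega$. By Serre duality,
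$$h^q(Z_e,\omega\otimes\mathscr H^k)=e\,h^q(Z,\omega\otimes\mathscr H^k).$$
The kernel of \eqref{surj} has dimension at most $h^q(Z_{e-1},\omega\otimes\mathscr H^k)\le(e-1)\,h^q(Z,\omega\otimes\mathscr H^k)$. So \eqref{surj} is surjective.
\end{proof}

We return to \S\ref{setup}. Let $V\subset B^\circ$ be open in the analytic topology and put $U_V=\pi^{-1}(V)$. Let
$$\delta:H^{\ell-1}(U_V,\omega_U)\to H^\ell(U_V,\omega_U)$$
be the connecting map of $0\to\omega_U\to\omega_{U_2/R_2}\to\omega_U\to0$. Let $\Tr:H^\ell(U_V,\Omega_U^{p+\ell})\to H^0(V,\Omega^p_V)$ be integration along the fibres, normalised to agree with the trace of duality theory.

\begin{lemma}\label{formula}
For $u\in H^{\ell-1}(U_V,\omega_U)$ put $\beta(u)=\Tr(\kappa\lrcorner u)\in H^0(V,\Omega_V^{g-1})$. Then, for every holomorphic function $f$ on $V$,
$$\Tr\delta(u)=\pm\dd\beta(u),\qquad \dd f\wedge\beta(u)=\pm\Tr(\xi(f)\cup u).$$
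\end{lemma}

\begin{proof}
Local trivialisations of $U_2$ differ by vector fields which represent $\kappa$. These act on forms of top degree by the Lie derivative, which is contraction followed by $\partial$. Hence $\delta(u)=\pm\partial(\kappa\lrcorner u)$. Integration along the fibres commutes with $\partial$ on Dolbeault representatives, and the first formula follows. For the second, contract the identity $\pi^*\dd f\wedge u=0$ with $\kappa$. This gives $\pi^*\dd f\wedge(\kappa\lrcorner u)=\pm\xi(f)\cup u$, to which we apply $\Tr$.
\end{proof}

\subsection{Regularity in codimension one.}

\begin{proof}[Proof of Theorem~\ref{key}]
\emph{Step 1: a semistable model.} The compact complex space $N$ has a versal deformation \cite{Gr}, and $\mathfrak N$ is induced by a formal arc in its base. By Artin approximation \cite{Ar}, some convergent arc agrees with this one modulo $\hbar^2$. We get a proper flat family $\mathcal N$ over a disc, with central fibre $N$, which is smooth along $U$ and induces $U_2$.

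Apply resolution of singularities and semistable reduction \cite{KKMS} to the irreducible component of $\mathcal N$ containing $U$. We obtain an integer $e\ge1$, a family $t$ on a manifold $\mathcal Y$ as in Lemma~\ref{lift}, and a projective morphism $\mathcal Y\to\mathcal N$ under which $\hbar=t^e$. Near $U$, the family $\mathcal Y$ is the base change of $\mathcal N$. The thickened fibre $Z_e$ maps to $N$. It is therefore projective, and $\rho$ induces a morphism $Z_e\to\PP^r$, which we also call $\rho$.

Let $Y$ be the component of $Z$ containing $U$, and let $E\subset Y$ be its intersection with the other components. Then $E$ is a reduced divisor disjoint from $U$, and $\omega|_Y=\omega_Y(E)$. The sections of $\omega|_Z$ vanishing on the other components form a subsheaf $\omega_Y\subset\omega|_Z$. Since $Y$ is normal and $\nu$ is finite, $\rho|_Y$ lifts to a morphism $\pi:Y\to B$. Since $U$ is proper over $B^\circ$, we have $U=\pi^{-1}(B^\circ)$.

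\emph{Step 2: coordinates.} We may assume $D\subset B\setminus B^\circ$. Let $s$ be a uniformiser of $\oo$. As $\nu$ is finite, there are rational functions $w_2,\dots,w_g$ on $\PP^r$, regular at the generic point of $\nu(D)$, which restrict to a transcendence basis of $\C(D)$. Then $\dd s,\dd w_2,\dots,\dd w_g$ is a basis of $\Omega^1_{\oo/\C}$. It suffices to show that $\xi(s)$ and the $\xi(w_j)$ lie in $H_\oo$.

Suppose that $w_j$ is regular on the open set $W\subset\PP^r$. The obstruction to lifting $\rho^*w_j$ to $\mathfrak N$ modulo $\hbar^2$ is a class in $H^1(\rho^{-1}(W),\OO_N)$. Pulling it back to $Y$ shows that $\xi(w_j)\in H_\oo$.

\emph{Step 3: a pole of order at least two.} Suppose that $\xi(s)\notin H_\oo$. Write $\xi(s)=s^{-k}x$ with $k\ge1$ and $x\in H_\oo\setminus sH_\oo$. Choose a linear form $\lambda:H_\oo\to\oo$ with $\lambda(x)=1$. Duality for the flat projective morphism $Y_\oo\to\Spec\oo$ gives exact sequences
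\begin{equation}\label{duality}
0\to\Ext^1_\oo\big(H^{j+1}(Y_\oo,\OO),\oo\big)\to H^{\ell-j}(Y_\oo,\omega_{Y_\oo/\oo})\to\Hom_\oo\big(H^j(Y_\oo,\OO),\oo\big)\to0 .
\end{equation}
Taking $j=1$, we find $u\in H^{\ell-1}(Y_\oo,\omega_Y)$ such that
$$\Tr(y\cup u)=\lambda(y)\,\dd s\wedge\dd w_2\wedge\dots\wedge\dd w_g\qquad\text{for all }y\in H_\oo .$$

Let $b\in D$ be a general point, let $W$ now be a small ball around $\nu(b)$, and let $V$ be the connected component of $\nu^{-1}(W)$ containing $b$. Then $s,w_2,\dots,w_g$ are coordinates on $V$, we have $V\setminus B^\circ=\{s=0\}$, and $u$ is defined on $\pi^{-1}(V)$. By the second formula of Lemma~\ref{formula}, on $V\cap B^\circ$ we have
$$\beta(u)=\pm s^{-k}\,\dd w_2\wedge\dots\wedge\dd w_g+\sum_{j=2}^g\pm\lambda(\xi(w_j))\,\dd s\wedge\dd w_2\wedge\dots\wedge\widehat{\dd w_j}\wedge\dots\wedge\dd w_g .$$
The coefficients in the sum are holomorphic at $b$, by Step 2. By the first formula, $\Tr\delta(u)$ has a pole of order $k+1\ge2$ along $\{s=0\}$.

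\emph{Step 4: the pole is at most simple.} Extend $u$ by zero over the other components of $\nu^{-1}(W)$, and apply the inclusion $\omega_Y\subset\omega|_Z$. This gives a class in $H^{\ell-1}(\rho^{-1}(W),\omega|_Z)$. As $W$ is Stein, Lemma~\ref{lift} lifts it to a class $\tilde u\in H^{\ell-1}(\rho^{-1}(W),\omega|_{Z_e})$. Let $v\in H^\ell(\rho^{-1}(W),\omega|_Z)$ be the image of $\tilde u$ under the connecting map of
$$0\to\omega|_Z\xrightarrow{\ t^e\ }\omega|_{Z_{e+1}}\to\omega|_{Z_e}\to0 .$$

We claim that $v$ restricts to $\delta(u)$ over $V\cap B^\circ$. Along $U$, the space $Z_{e+1}$ is the base change of $U_2$ by $\hbar\mapsto t^e$. In particular $Z_e$ is the trivial deformation there, and we can write $\tilde u=u+tu_1+\dots+t^{e-1}u_{e-1}$. The connecting map is $\C[t]$-linear and its target is killed by $t$. So it kills the terms $t^ju_j$, and it sends $u$ to $\delta(u)$. This proves the claim.

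The function $s$ vanishes on the reduced divisor $E\cap\pi^{-1}(V)$, so multiplication by $s$ maps $\omega|_Y=\omega_Y(E)$ to $\omega_Y$. Therefore $s\,\delta(u)$ extends to a class in $H^\ell(\pi^{-1}(V),\omega_Y)$. The direct image of a Dolbeault representative is a $\bar\partial$-closed current of type $(g,0)$ on $V$, that is, a holomorphic form. Hence $s\Tr\delta(u)$ is holomorphic on $V$, contradicting Step 3.
\end{proof}

\subsection{Néron models.}

\begin{corollary}\label{neron}
In the setting of Theorem~\ref{key}, let $\cJ_K$ be an abelian variety over $K$, with Néron model $\cJ_\oo$ over $\oo$. Let $j:\cJ_K\to\Pic^0_{U_K/K}$ be a homomorphism with finite kernel. If $x\in\Lie\cJ_K$ and $\dd j(x)\in\xi(\oo)$, then $x\in\Lie\cJ_\oo$.
\end{corollary}

\begin{proof}
The sheaf $R^\ell\pi_*\omega_Y$ is torsion-free by Kollár's theorem \cite{Ko}. By \eqref{duality} with $j=0$, the module $H^1(Y_\oo,\OO)$ is therefore free. Thus $Y_\oo$ is cohomologically flat in degree zero, and $\Pic_{Y_\oo/\oo}$ is an algebraic space locally of finite type \cite[8.3, Theorem 1]{BLR}. Let $G$ be the schematic closure of $\Pic^0_{U_K/K}$ in it. This is a flat group space over $\oo$, and it is smooth because the residue characteristic is zero.

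By Poincaré reducibility there is a homomorphism $\varphi:\Pic^0_{U_K/K}\to\cJ_K$ such that $\varphi\circ j$ is multiplication by an integer $a\neq0$. The Néron mapping property, applied to an étale atlas, extends $\varphi$ to $G\to\cJ_\oo$.

By Theorem~\ref{key}, $\dd j(x)$ comes from a class in $H^1(Y_\oo,\OO)$. This class defines an $\oo[\epsilon]$-point of $\Pic_{Y_\oo/\oo}$, which lies in $G$ because $\oo[\epsilon]$ is flat over $\oo$. Its image in $\cJ_\oo$ shows that $ax\in\Lie\cJ_\oo$.
\end{proof}

\section{DQ modules and stable pairs}\label{s2}

We first twist the canonical quantisation of $X$ into a sheaf of algebras, so that its modules have global sections. We then show that the moduli scheme of stable pairs deforms along with $X$. Quantised sheaves are always taken in the analytic topology.

\subsection{A DQ-algebra.}

Given a Čech $2$-cocycle $c$ with values in $R^\times$, a \emph{$c$-twisted} module is a family of local modules with gluing maps whose composite on triple overlaps is multiplication by $c$. Twists multiply under tensor products. For instance, an $a$-th root of a line bundle always exists as a line bundle twisted by a cocycle of $a$-th roots of unity.

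We use the following results; see also \cite{GS,Ml1}.

\begin{theorem}[Polesello--Schapira \cite{PS}, D'Agnolo--Schapira \cite{DS}]\label{ds}
A holomorphic symplectic manifold carries a canonical DQ-algebroid $\sW$ over $R$, compatible with local symplectomorphisms. Its reduction modulo $\hbar$ is the structure sheaf, and its commutator induces the Poisson bracket. For a Lagrangian submanifold $L$ there is an $\hbar$-torsion-free $\sW$-module $\mathscr D_L$ on $L$, twisted by the same cocycle of signs as $K_L^{1/2}$, with $\mathscr D_L/\hbar\mathscr D_L=K_L^{1/2}$.
\end{theorem}

\begin{proposition}\label{algebra}
Let $X$ be a projective hyperkähler variety and $\gamma\in\NS(X)_\Q$. There is a sheaf of $R$-algebras $\sA$ on $X$, locally isomorphic to $\sW$, with the following property. For every Lagrangian $i:L\to X$ and every line bundle $\mathscr M$ satisfying \eqref{orient}, the sheaf $i_*\mathscr M$ is the reduction of an $\hbar$-torsion-free $\sA$-module.
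\end{proposition}

\begin{proof}
Let $\mathscr T$ be an $a$-th root of a line bundle of class $a\gamma$, and let $c$ be its twist. Represent $\bar\sigma\in H^2(X,\C)$ by a Čech cocycle on a Stein cover. We construct a series $b\in\hbar R$ and a locally free right $\sW$-module $\mathscr P$ of rank one, twisted by $c\exp(b\bar\sigma)$, which lifts $\mathscr T$.

Suppose that $b$ and the gluing maps of $\mathscr P$ have been found modulo $\hbar^k$, and lift them arbitrarily. Modulo $\hbar^{k+1}$, the twisted cocycle condition fails by $\hbar^k$ times a $2$-cocycle with values in $\OO_X$. The group $H^2(X,\OO_X)$ is spanned by the image of $\bar\sigma$. So we can make this cocycle a coboundary by changing the coefficient of $\hbar^k$ in $b$, and then correct the gluing maps. In the limit we obtain $\mathscr P$. Let $\sA$ be its sheaf of endomorphisms, which is untwisted.

Now let $L$ and $\mathscr M$ be given. The immersion $i$ factors as a closed embedding into a complex manifold $X'$, followed by a local isomorphism $X'\to X$. Theorem~\ref{ds} applied to $X'$ gives $\mathscr D_L$. The $2a$-th power of the twisted line bundle $\mathscr M\otimes i^*\mathscr T^{-1}\otimes K_L^{-1/2}$ is an ordinary line bundle with torsion Chern class, so it has a flat holomorphic connection. This induces a flat connection on the twisted line bundle itself; let $\mathbf V$ be the twisted local system of flat sections.

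The $i^{-1}\sA$-module $i^{-1}\mathscr P\otimes_\sW(\mathscr D_L\otimes_\C\mathbf V)$ is $\hbar$-torsion-free, reduces to $\mathscr M$, and is twisted by $\exp(b\,i^*\bar\sigma)$. Since $i^*\bar\sigma=0$ in $H^2(L,\C)$, this twist is the coboundary of a cochain congruent to $1$ modulo $\hbar$. We untwist by this cochain and push forward along the finite map $i$.
\end{proof}

\subsection{Stable pairs.}\label{pairs}

A \emph{stable pair} on $X$ is a pure coherent sheaf $F$ of dimension $n$ with a section $s:\OO_X\to F$ whose cokernel has dimension less than $n$. Stable pairs with a fixed Hilbert polynomial have a fine projective moduli scheme $Q$ \cite{LP,Li}. The Chow form of a flat family of sheaves is defined over any base scheme \cite{KM}. It gives a morphism of schemes
\begin{equation}\label{chow}
\rho:Q\longrightarrow\PP^r
\end{equation}
which sends $(F,s)$ to the Chow point of the cycle of $F$.

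Fix an affine open subset $\Spec A\subset Q$, and let $(F,s)$ now be the universal pair on $X_A=X\times\Spec A$. For every $A$-module $J$ we have
\begin{equation}\label{pure}
\Hom(\coker s,F\otimes_AJ)=0 .
\end{equation}
Indeed, we may take $J$ finitely generated. By flatness and purity, the associated points of $F\otimes_AJ$ are then generic points of the supports of fibres of $F$, and $\coker s$ vanishes at such points.

Let $S$ be a $\C$-algebra. A quasi-coherent sheaf $G$ on $X_S$ can be viewed as a quasi-coherent sheaf on $X$ with an action of $S$. Its analytification is a sheaf $G^{\rm an}$ of $\OO_X^{\rm an}\otimes_\C S$-modules.

\begin{lemma}\label{gaga}
Let $G$ be a sheaf on $X_S$ with a left resolution by finite sums of line bundles $\OO(-a)$.
\begin{enumerate}
\item For quasi-coherent $G'$ we have $\Ext^q_{X_S}(G,G')=\Ext^q_{\OO_X^{\rm an}\otimes S}(G^{\rm an},G'^{\rm an})$.
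\item For $S=A$, the functor $J\mapsto\Ext^q_{X_A}(G,F\otimes_AJ)$ commutes with products.
\end{enumerate}
\end{lemma}

\begin{proof}
The spectral sequence of the resolution reduces both statements to $G=\OO(-a)$. The first is then Serre's comparison theorem, because $G'$ is a filtered union of coherent $\OO_X$-modules and cohomology commutes with filtered colimits in both topologies. The second holds because the cohomology of $F(a)\otimes_AJ$ is computed by tensoring $J$ with a finite complex of finitely generated projective $A$-modules.
\end{proof}

From now on we omit the superscript ``an''.

\subsection{Quantised pairs.}

For a commutative $R_k$-algebra $S$ put $\sA_S=\sA\otimes_RS$. Let $\mathcal Q_A(S)$ be the set of isomorphism classes of $S$-flat $\sA_S$-modules with a global section, whose reduction modulo $\hbar$ is isomorphic to the pullback of $(F,s)$ under some homomorphism $A\to S/\hbar S$. This homomorphism is unique by Lemma~\ref{gaga}. Such pairs have no non-trivial automorphisms, by \eqref{pure} and the $\hbar$-adic filtration.

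\begin{proposition}\label{represent}
On $R_k$-algebras, the functor $\mathcal Q_A$ is represented by a finitely generated $R_k$-algebra $A_k$. We have $A_1=A$ and $A_{k+1}/\hbar^k=A_k$.
\end{proposition}

\begin{proof}
The case $k=1$ is clear. Suppose that $A_k$ exists, with universal pair $(\sF,s)$. For an $A$-module $J$, define a \emph{$J$-extension} to be a square-zero extension of $R_{k+1}$-algebras
$$0\to J\to S\to A_k\to0$$
together with a lift of $(\sF,s)$ to $\mathcal Q_A(S)$. Let $\Psi(J)$ be the set of isomorphism classes of $J$-extensions. We first show that $\Psi=\Hom_A(I,-)$ for some $A$-module $I$.

Choose a surjection $P=R_{k+1}[x_1,\dots,x_p]\to A_k$ with kernel $\mathfrak k$. Put $S'=P/(\mathfrak k^2+\hbar\mathfrak k)$ and $\mathfrak n=\mathfrak k/(\mathfrak k^2+\hbar\mathfrak k)$. An algebra extension of $A_k$ by $J$, with chosen lifts of the $x_a$, is the pushout of $S'$ along a unique $\varphi\in\Hom_A(\mathfrak n,J)$.

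Put $G=F\otimes_AJ$, and let $C$ be the complex $\sA_{S'}\xrightarrow{s}\sF$ in degrees $-1$ and $0$. An element of $\Ext^1_{\sA_{S'}}(C,G)$ is an extension of $\sF$ by $G$ with a lift of $s$. Multiplication by $\mathfrak n$ on this extension gives a map $F\otimes_A\mathfrak n\to G$. By the local criterion of flatness, the flat lifts of $(\sF,s)$ over the pushout correspond exactly to the elements for which this map is $1\otimes\varphi$. Thus $J$-extensions with chosen lifts of the $x_a$ are classified by
$$\Phi(J)=\Hom_A(\mathfrak n,J)\times_{\Hom(F\otimes\mathfrak n,\,G)}\Ext^1_{\sA_{S'}}(C,G).$$

The functor $\Phi$ is left exact, because $\Ext^0(C,G)=0$ by \eqref{pure}. We claim that it commutes with products. By flatness of $\sF$ and Lemma~\ref{gaga}, we have $\Ext^q_{\sA_{A_k}}(\sF,G)=\Ext^q_{X_A}(F,G)$. The definition of $C$ and change of rings along $S'\to A_k$ therefore give exact sequences
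$$\Hom(F,G)\to H^0(G)\to\Ext^1_{\sA_{S'}}(C,G)\to\Ext^1_{\sA_{S'}}(\sF,G)\to H^1(G),$$
$$0\to\Ext^1_{X_A}(F,G)\to\Ext^1_{\sA_{S'}}(\sF,G)\to\Hom(F\otimes\mathfrak n,G)\to\Ext^2_{X_A}(F,G).$$
The claim follows from Lemma~\ref{gaga} and the five lemma. A left exact additive functor on $A$-modules which commutes with products is representable \cite{Wa}. So $\Phi=\Hom_A(I',-)$ for some $I'$.

Changing the lifts of the $x_a$ defines a natural action of $J^p$ on $\Phi(J)$, with quotient $\Psi(J)$. By Yoneda's lemma, this action is translation through a linear map $J^p\to\Phi(J)$ induced by some $I'\to A^p$. This linear map is injective. Indeed, an element of its kernel has the form $(\partial x_a)_a$, where $\partial:A\to J$ is a derivation such that $1+\partial$ preserves the constant pair over $A_k\oplus J$. Reducing modulo $\hbar$, we get $\partial=0$, because $Q$ is a fine moduli scheme.

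It follows that $I'\to A^p$ is surjective, hence split, and that $\Psi=\Hom_A(I,-)$ with $I=\ker(I'\to A^p)$. Since $J^p$ acts freely, $J$-extensions have no non-trivial automorphisms. Let $A_{k+1}$ be the universal $I$-extension. It has exactly one morphism to each $J$-extension.

The pair over $A_{k+1}/\hbar^k$ is classified by a homomorphism $A_k\to A_{k+1}/\hbar^k$. This homomorphism splits the extension $A_{k+1}/\hbar^k\to A_k$ and makes the pair constant. So the projection $I\to I/\hbar^kA_{k+1}$ is zero. Thus $I=\hbar^kA_{k+1}$, which shows that $A_{k+1}/\hbar^k=A_k$ and that $A_{k+1}$ is finitely generated.

Finally, let $T$ be an $R_{k+1}$-algebra and $\tau\in\mathcal Q_A(T)$. Put $J=\hbar^kT$, and let $A_k\to T/J$ classify the reduction of $\tau$. A homomorphism $A_{k+1}\to T$ inducing $\tau$ must lift this map. It therefore amounts to a morphism of extensions from $A_{k+1}$ to $S=T\times_{T/J}A_k$. A flat $S$-module is the same as flat modules over $T$ and $A_k$ with an identification over $T/J$ \cite[\S3]{Sl}. Hence $\tau$ and $(\sF,s)$ glue to a $J$-extension with algebra $S$, and there is exactly one homomorphism $A_{k+1}\to T$ inducing $\tau$.
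\end{proof}

For $f\in A$, the functor $\mathcal Q_{A[1/f]}$ is the subfunctor of $\mathcal Q_A$ on which $f$ is invertible modulo $\hbar$. It is represented by the corresponding localisation of $A_k$. The formal spectra of the rings $\varprojlim A_k$ therefore glue.

\begin{corollary}\label{formal}
Quantised pairs are parametrised by a formal scheme $\mathfrak Q$, topologically of finite type over $R$, whose special fibre is $Q$.
\end{corollary}

\section{Applications}\label{s3}

We review families of Lagrangians and the Donagi--Markman form, and then place them in the setting of \S\ref{setup}. The main theorems follow once the obstruction has been computed. Throughout, $i:L\to X$ is a relatively orientable Lagrangian with $g=h^{1,0}(L)>0$.

\subsection{Families of Lagrangians.}

For embedded $L$ the material of this paragraph is essentially contained in \cite{Vo,Ra,DM}. We include the arguments in order to cover Definition~\ref{def}.

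\begin{lemma}\label{family}
The cycles of the small deformations of $i$ have an irreducible Zariski closure of dimension $g$. Over a smooth dense open subset $B^\circ$ of its normalisation $B$ there is a smooth projective family $p:\cL\to B^\circ$ of Lagrangians, deformation equivalent to $i$, and contraction with $\sigma$ gives an isomorphism
\begin{equation}\label{voisin}
T_{B^\circ}\cong p_*\Omega^1_{\cL/B^\circ}.
\end{equation}
\end{lemma}

\begin{proof}
Deforming $i$ amounts to deforming the submanifold $L$ of the manifold $X'$ from the proof of Proposition~\ref{algebra}. On a deformation over an Artin ring, the relative Hodge--de Rham spectral sequence degenerates, and its terms are free and commute with base change. The pullback of $\sigma$ has zero class, so it vanishes. The normal bundle is therefore the bundle of relative $1$-forms, and its sections commute with base change. By $T^1$-lifting, the deformation space is smooth of dimension $g$.

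The nearby maps are again Lagrangians, since the dimension of the double locus is upper semicontinuous. Each is the normalisation of its image, so distinct deformations have distinct cycles.

Embed $L$ in a projective space $\PP$ by a high power of $i^*\OO_X(1)$. This embedding extends to all small deformations. Hence they all come from one irreducible component of the Hilbert scheme of $X\times\PP$ through the graph of $i$. Conversely, the points of this component near the graph give deformations of $i$. Its image in the Chow variety is therefore irreducible of dimension $g$, and its general point is the cycle of a Lagrangian.

Let $\cL$ be the normalisation of the universal cycle over a small open subset $B^\circ$. The family is effective, so its Kodaira--Spencer map is generically injective. Both sides of \eqref{voisin} have rank $g$, so the map is an isomorphism after shrinking $B^\circ$.
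\end{proof}

Let $\cJ\to B^\circ$ be the relative Albanese scheme. By \eqref{voisin} we have
\begin{equation}\label{lie}
\Lie\cJ=\Omega^1_{B^\circ},
\end{equation}
so $\cJ$ is the quotient of $T^*B^\circ$ by a family of lattices.

\begin{lemma}\label{form}
The canonical symplectic form on $T^*B^\circ$ descends to a form $\Omega$ on $\cJ$, which is regular on every smooth variety birational to $\cJ$. If $\bar\cJ$ is such a variety and is projective, there is a morphism of Hodge structures $T(X)\to H^2(\bar\cJ,\Q)$ sending $\sigma$ to $\Omega$.
\end{lemma}

\begin{proof}
Let $\sigma_1,\sigma_2$ be the pullbacks of $\sigma$ to $\cL\times_{B^\circ}\cL$. Locally on this space, choose a family of paths in the fibres of $p$ joining the two points. Integrating $\sigma$ along the paths gives a $1$-form $\lambda$, and $\dd\lambda=\pm(\sigma_1-\sigma_2)$ by Stokes' theorem.

Since $\sigma$ vanishes on the fibres, $\lambda(v)$ is the integral along the path of the $1$-form which \eqref{voisin} attaches to the image of $v$ in $T_{B^\circ}$. In other words, $\lambda$ is the pullback of the tautological form of $T^*B^\circ$ under a local lift of the difference map $\cL\times_{B^\circ}\cL\to\cJ$. The same computation for closed paths shows that the local sections of the lattice are closed $1$-forms. Hence $\Omega$ exists, and its pullback under the difference map is $\pm(\sigma_1-\sigma_2)$.

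The sum of $g$ difference maps is a surjection from the $2g$-th fibre power of $\cL$ onto $\cJ$. Choose a subvariety of this fibre power which is dominant and generically finite over $\cJ$, and a smooth projective model $\Sigma$ of it mapping to $\bar\cJ$ and to $X^{2g}$. The pullback of $\Omega$ to $\Sigma$ is a signed sum of pullbacks of $\sigma$. Taking the trace along $\Sigma\to\bar\cJ$ and dividing by the degree proves both assertions.
\end{proof}

\subsection{Divisors on Lagrangians.}

Choose $\gamma$ as in \eqref{orient}. On each $L_b$, the class $c=\frac12c_1(K_{L_b})+\gamma$ is of type $(1,1)$ and comes from an integral class. Add a large multiple of an ample class to $\gamma$ and shrink $B^\circ$. We may then assume that $c-c_1(K_{L_b})$ is ample and that line bundles of class $c$ have Euler characteristic $h>0$. By Kodaira vanishing they have no higher cohomology. We may also assume that the finite map $\nu:B\to\PP^r$ given by Chow coordinates is injective on $B^\circ$.

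Let $U$ be a connected component of the scheme of relative effective divisors of class $c$ on $\cL\to B^\circ$. It is an étale locally trivial $\PP^{h-1}$-bundle over a component of the relative Picard scheme. Thus $\pi:U\to B^\circ$ is a smooth projective surjection of relative dimension $\ell=g+h-1$. Sending a divisor $\Gamma\subset L_b$ to the direct image of $\OO(\Gamma)$ on $X$, with its canonical section, defines a morphism from $U$ to a moduli scheme $Q$ of stable pairs. Let $\sA$ be given by Proposition~\ref{algebra} for this $\gamma$, and let $\mathfrak Q$ be given by Corollary~\ref{formal}.

\begin{proposition}\label{open}
The morphism $U\to Q$ is an open immersion, and $\mathfrak Q$ is flat over $R$ along $U$.
\end{proposition}

\begin{proof}
The morphism is injective on points: the support of the sheaf determines $b$, and the section determines $\Gamma$ away from the double locus, hence everywhere.

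Let $F$ be the direct image of $\OO(\Gamma)$. Locally in the analytic topology, $F$ is the direct sum of the structure sheaves of smooth branches. Distinct branches meet in codimension at least $2$, so by depth there are no local $\Hom$ or $\Ext^1$ between them. Hence the local $\Hom$ and $\Ext^1$ sheaves of $F$ with itself are the direct images of $\OO_{L_b}$ and of the normal bundle $\Omega^1_{L_b}$. It follows that $\dim\Ext^1(F,F)\le2g$.

The tangent space of $Q$ at $(F,s)$ maps to $\Ext^1(F,F)$ with kernel $H^0(F)/\C s$. Its dimension is therefore at most $2g+h-1=\dim U$. So $Q$ is smooth of dimension $\dim U$ along the image of $U$, and $U\to Q$ is an open immersion by Zariski's main theorem.

By Proposition~\ref{algebra}, $F$ lifts to an $\hbar$-torsion-free $\sA$-module. The section $s$ lifts compatibly modulo every power of $\hbar$, since $H^1(F)=0$. Thus every closed point of $U$ lifts to an $R$-point of $\mathfrak Q$.

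Let $\Spec A\subset U$ be an affine open subset. As $A$ is smooth, we can write $\varprojlim A_k=A[\![\hbar]\!]/\mathfrak a$. Suppose that $\mathfrak a$ contains an element $\hbar^a(f_0+\hbar f_1+\cdots)$ with $f_0\neq0$. Choose a closed point at which $f_0$ does not vanish. Evaluating at an $R$-point lifting it, we find that $\hbar^a$ times a unit is zero in $R$, which is absurd. So $\mathfrak a=0$.
\end{proof}

Let $\mathfrak N\subset\mathfrak Q$ be the closed formal subscheme defined by the ideal of $\hbar$-power torsion. It is flat over $R$. Its special fibre $N$ is closed in $Q$, hence projective, and contains $U$ as an open subscheme. Together with \eqref{chow} and $\nu$, this gives data as in \S\ref{setup}.

\subsection{The obstruction is the Hamiltonian vector field.}

Let $\mathbf D\subset\cL\times_{B^\circ}U$ be the universal divisor. For $x\in L_b$, write $\OO(\mathbf D)_x$ for the restriction of $\OO(\mathbf D)$ to $\{x\}\times U_b$. The rule $x-y\mapsto\OO(\mathbf D)_x\otimes\OO(\mathbf D)_y^{-1}$ defines a homomorphism
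$$j:\cJ\longrightarrow\Pic^0_{U/B^\circ}.$$
Each component of $U_b$ is a projective bundle over a translate of $\Pic^0(L_b)$, and on it $j$ gives the duality between $\Alb(L_b)$ and $\Pic^0(L_b)$. In particular $j$ is injective.

\begin{proposition}\label{hamilton}
For a local function $f$ on $B^\circ$, regard $\dd f$ as a section of $\Lie\cJ$ by \eqref{lie}. Then $\xi(f)=\pm\dd j(\dd f)$.
\end{proposition}

\begin{proof}
We use the relation between first order quantisations and connections; compare \cite{BGKP}. Fix $b\in B^\circ$ and a component $U'$ of $U_b$. Cover $U$ by affine open sets $V_\alpha$ and trivialise $U_2$ on each of them. The trivialisations differ by vector fields $\kappa_{\alpha\beta}$ representing $\kappa$. They give families $\sF_\alpha$ of quantised pairs over $(V_\alpha\cap U')\times\Spec R_2$, lifting the direct image of $\OO(\mathbf D)$. Fix also one divisor $\Gamma_0\in U'$ and one lift $\sF_0$ of its pair to $R_2$.

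Work away from the double locus, and let $\mathscr I$ be the ideal of $L_b$ in $X$. Let $a$ be a local section of $\sA$ whose reduction $\bar a$ lies in $\mathscr I$. Then $a$ acts on $\sF_\alpha$ as $\hbar P^\alpha_a$, where $P_a^\alpha$ is an operator on $\OO(\mathbf D)$. For any local section $a'$ of $\sA$ we have
$$P^\alpha_a(\bar a'v)=\bar a'P^\alpha_av+\{\bar a,\bar a'\}v,\qquad P^\alpha_{a'a}=\bar a'P^\alpha_a,\qquad P^\alpha_{\hbar a'}=\bar a' .$$
The same holds for the operators $P^0_a$ on $\OO(\Gamma_0)$ given by $\sF_0$. For a local homomorphism $\phi:\OO(\Gamma_0)\to\OO(\mathbf D)$, put
$$\nabla^\alpha_a\phi=P^\alpha_a\circ\phi-\phi\circ P^0_a .$$
By the first identity, $\nabla_a^\alpha\phi$ is again a homomorphism, and $\nabla^\alpha_a$ satisfies the Leibniz rule along the Hamiltonian vector field of $\bar a$. By the other two, $\nabla_a^\alpha$ depends only on the class of $\bar a$ in $\mathscr I/\mathscr I^2\cong T_{L_b}$, and does so linearly. Thus $\nabla^\alpha$ is a connection in the direction of $L_b$ on $\OO(\mathbf D-\Gamma_0\times U')$. By Hartogs' theorem it extends across the double locus, to all of $L_b\times(V_\alpha\cap U')$.

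On an overlap, $\sF_\beta$ is the Baer sum of $\sF_\alpha$ and the ordinary first order deformation given by $\pm\kappa_{\alpha\beta}$. On the latter, $\bar a$ acts by its derivative along the normal vector field of $L_b$ defined by $\dd\pi(\kappa_{\alpha\beta})$. Under \eqref{voisin}, this says that
$$\nabla^\beta-\nabla^\alpha=\pm\,\dd\pi(\kappa_{\alpha\beta}).$$
Hence $\dd\pi(\kappa)|_{U'}\in H^0(\Omega^1_{L_b})\otimes H^1(U',\OO)$ is, up to sign, the Atiyah class of $\OO(\mathbf D-\Gamma_0\times U')$ in the direction of $L_b$.

The contraction of this Atiyah class with a vector $v\in T_xL_b$ is the derivative of $x\mapsto\OO(\mathbf D)_x$ along $v$. That is $\dd j$ applied to the image of $v$ in $\Lie\Alb(L_b)=H^0(\Omega^1_{L_b})^\vee$. Such images span $\Lie\Alb(L_b)$, and the proposition follows.
\end{proof}

\subsection{Compactification.}

\begin{theorem}\label{codimone}
For every prime divisor $D\subset B$, the form $\Omega$ is symplectic on the Néron model of $\cJ$ over $\oo=\OO_{B,D}$.
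\end{theorem}

\begin{proof}
Spread the Néron model out to a smooth group scheme over an open subset of $B$ meeting $D$, with étale coordinates $y_1,\dots,y_g$. The form $\Omega$ is regular on it by Lemma~\ref{form}. By Proposition~\ref{hamilton} and Corollary~\ref{neron}, each $\dd y_a$ lies in $\Lie\cJ_\oo$. After shrinking the open subset, it defines a regular invariant vector field $v_a$. We have $v_a\lrcorner\,\Omega=\pm\dd y_a$, since this holds on $T^*B^\circ$.

The $\dd y_a$ are independent at every point, so the $v_a$ are independent and span the vertical tangent space. If a tangent vector $v$ lies in the kernel of $\Omega$, then $\dd y_a(v)=\pm\Omega(v_a,v)=0$ for all $a$. Thus $v=\sum c_av_a$ is vertical, and $0=v\lrcorner\,\Omega=\pm\sum c_a\dd y_a$ gives $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a smooth projective compactification $\bar\cJ$ of $\cJ$ with a morphism to $B$. Finitely many prime divisors $D$ lie in $B\setminus B^\circ$. After blowing up outside $\cJ$, we may assume that for each of them the identity component of the special fibre of the Néron model appears as a divisor on $\bar\cJ$.

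The divisor of $\Omega^g$ is an effective canonical divisor on $\bar\cJ$, disjoint from $\cJ$. By Theorem~\ref{codimone}, every prime divisor of $B$ is the image of a prime divisor not contained in it. An effective vertical divisor with this property is called very exceptional over $B$. When the canonical class is represented by such a divisor, the minimal model program over $B$ with scaling terminates and contracts it \cite[Theorem 1.8]{Bi}; compare \cite[Theorem 1]{Sa}.

No step of the program changes $\cJ$. The outcome is a projective $\Q$-factorial terminal variety $M\to B$, on whose smooth locus $\Omega^g$ has no zeros. By Lemma~\ref{form}, $M$ is a symplectic variety. The fibres over $B^\circ$ are Lagrangian by construction.

A polarisation of $X$ gives an isogeny $\Pic^0_{\cL/B^\circ}\to\cJ$. In characteristic zero it extends to étale maps of Néron models. The pullback of $\Omega$ therefore satisfies Theorem~\ref{codimone} and is regular on smooth compactifications, and the same argument applies to it.
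\end{proof}

\subsection{The cycle space.}

\begin{proof}[Proof of Theorem~\ref{cycle}]
The variety $M$ is klt with trivial canonical class. The base of any contraction of such a variety carries a boundary $\Delta$ as in part 1, by Ambro's theorem \cite[Theorem 0.2]{Am}.

By the decomposition theorem \cite[Theorem 1.5]{HP}, $M$ has a quasi-étale cover
$$M'=M_0\times M_1\times\dots\times M_m,$$
where $M_0$ is an abelian variety and the other factors are irreducible symplectic or Calabi--Yau. The factors other than $M_0$ have no $1$-forms, so $\Omega$ pulls back to a sum of forms $\Omega_a$ on the factors. Each $\Omega_a$ is symplectic. Hence $M_1,\dots,M_m$ are irreducible symplectic.

As $H^1(M_a,\OO)=0$ for $a\ge1$, an ample line bundle on $B$ pulls back to an exterior product of line bundles, each of them semiample. The Stein factorisation of $M'\to B$ therefore has the form
$$M'\xrightarrow{\ \prod f_a\ }B_0\times\dots\times B_m\longrightarrow B .$$
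The general fibre of each $f_a$ is isotropic, and their dimensions add up to $g$. So every $f_a$ is a Lagrangian fibration. In particular $f_0$ is the quotient by an abelian subvariety of dimension $\dim B_0$. The base of a Lagrangian fibration of an irreducible symplectic variety is a $\Q$-factorial klt Fano variety of Picard number one \cite[Theorems 3 and 4]{Sw}. This proves part 2.

The cover $M'\to M$ is étale over $\cJ$, by purity of the branch locus. Thus the general fibre of $\prod f_a$ is isogenous to the corresponding $\Alb(L_b)$. Over a dense open subset of $\prod B_a$ we get an isomorphism of variations of Hodge structure
\begin{equation}\label{split}
H^1(L_b,\Q)\cong\bigoplus_{a=0}^mR^1f_{a*}\Q .
\end{equation}
The summand with $a=0$ is constant of rank $2\dim B_0$, and the whole variation is constant along $B_0$. Either hypothesis of part 3 therefore forces $B_0$ to be a point.

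Klt Fano varieties are rationally connected \cite{Zh}, so $B$ is then rationally connected. Any two of its points are joined by a chain of rational curves, and the members of a family of cycles over $\PP^1$ are rationally equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{irred}]
Since the monodromy is infinite, \eqref{split} shows that $m\ge1$. Let $\tilde M_1$ be a resolution of $M_1$. Take the morphism of Lemma~\ref{form}, pull it back to a product of resolutions of the $M_a$, and restrict to the factor $\tilde M_1$. This gives a morphism of Hodge structures $T(X)\to H^2(\tilde M_1,\Q)$ sending $\sigma$ to $\Omega_1$. It is injective because $T(X)$ is irreducible.

As $M_1$ has rational singularities, $H^2(M_1,\Q)$ injects into $H^2(\tilde M_1,\Q)$ with cokernel of type $(1,1)$. Hence $T(X)\subset H^2(M_1,\Q)$. An ample class on $M_1$ and the pullback of an ample class on $B_1$ are independent Hodge classes, while $T(X)$ contains no non-zero Hodge class. This gives the bound on $b_2(M_1)$.

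If the very general $\Alb(L_b)$ is simple, then \eqref{split} forces $M'=M_1$. Every quasi-étale cover of $M$ is dominated by a quasi-étale cover of $M_1$, so its reflexive forms are generated by $\Omega$. Thus $M$ is irreducible symplectic. The argument just given applies to $M$, and \cite{Sw} applies to $M\to B$.
\end{proof}

\subsection{Examples.}

\begin{example}
Let $L$ be a smooth fibre of a Lagrangian fibration of $X$. Then $K_L$ is trivial and the cycle space is the base of the fibration. Theorem~\ref{main} compactifies the associated Albanese and Picard fibrations symplectically over that base. In \cite{Sa} this is done when the fibration has local sections in codimension one; here no such assumption is needed.
\end{example}

\begin{example}
Let $X$ be the variety of lines on a cubic fourfold, and $L$ the surface of lines in a smooth hyperplane section. Then $K_L$ is the restriction of the Plücker class, so $L$ is relatively orientable. The variety $M$ is a birational model of the tenfold of \cite{LSV}, obtained here without studying singular cubic threefolds.
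\end{example}

\begin{example}\label{sextic}
Let $X\to\PP^2$ be the double cover branched along a smooth sextic. The preimage of a general tangent line to the sextic has one node, and its normalisation $L\to X$ is an unramified map from a curve of genus one. It satisfies all the conditions of Definition~\ref{def}, except that the double locus has codimension one. Its cycle space is the sextic itself, a curve of genus $10$, so Theorems~\ref{main} and~\ref{cycle} fail. The form $\Omega$ still exists and is regular on compactifications. What breaks down is Proposition~\ref{open}: the node can be smoothed, so $U$ is not open in $Q$.
\end{example}

\begin{thebibliography}{99}
\small
\bibitem{Am} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).
\bibitem{Ar} M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).
\bibitem{Ba} C.~Bai, \emph{On Abel--Jacobi maps of Lagrangian families}, Math. Z. 304 (2023).
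\bibitem{BGKP} V.~Baranovsky, V.~Ginzburg, D.~Kaledin, J.~Pecharich, \emph{Quantization of line bundles on Lagrangian subvarieties}, Selecta Math. 22 (2016).
\bibitem{Be} T.~Beckmann, \emph{Atomic objects on hyper-Kähler manifolds}, J. Algebraic Geom. 34 (2025).
\bibitem{Bi} C.~Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IHÉS 115 (2012).
\bibitem{BLR} S.~Bosch, W.~Lütkebohmert, M.~Raynaud, \emph{Néron models}, Springer, 1990.
\bibitem{Bo} A.~Bottini, \emph{Towards a modular construction of OG10}, Compos. Math. 160 (2024).
\bibitem{BMS} A.~Bottini, E.~Macrì, P.~Stellari, \emph{Hyper-Kähler varieties: Lagrangian fibrations, atomic sheaves, and categories}, arXiv:2603.23033.
\bibitem{DS} A.~D'Agnolo, P.~Schapira, \emph{Quantization of complex Lagrangian submanifolds}, Adv. Math. 213 (2007).
\bibitem{DM} R.~Donagi, E.~Markman, \emph{Spectral covers, algebraically completely integrable Hamiltonian systems, and moduli of bundles}, Lecture Notes in Math. 1620, Springer, 1996.
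\bibitem{DJ} P.~Du~Bois, P.~Jarraud, \emph{Une propriété de commutation au changement de base des images directes supérieures du faisceau structural}, C. R. Acad. Sci. Paris 279 (1974).
\bibitem{EV} H.~Esnault, E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkhäuser, 1992.
\bibitem{Gr} H.~Grauert, \emph{Der Satz von Kuranishi für kompakte komplexe Räume}, Invent. Math. 25 (1974).
\bibitem{GS} S.~Gunningham, P.~Safronov, \emph{Deformation quantization and perverse sheaves}, arXiv:2312.07595.
\bibitem{HP} A.~Höring, T.~Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).
\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.
\bibitem{KM} F.~Knudsen, D.~Mumford, \emph{The projectivity of the moduli space of stable curves I: preliminaries on ``det'' and ``Div''}, Math. Scand. 39 (1976).
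\bibitem{Ko} J.~Kollár, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).
\bibitem{LSV} R.~Laza, G.~Saccà, C.~Voisin, \emph{A hyper-Kähler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold}, Acta Math. 218 (2017).
\bibitem{LP} J.~Le~Potier, \emph{Systèmes cohérents et structures de niveau}, Astérisque 214 (1993).
\bibitem{Li} Y.~Lin, \emph{Moduli spaces of stable pairs}, Pacific J. Math. 294 (2018).
\bibitem{LLX} Y.~Liu, Z.~Liu, C.~Xu, \emph{Irreducible symplectic varieties with a large second Betti number}, arXiv:2410.01566.
\bibitem{Ma} E.~Markman, \emph{Stable vector bundles on a hyper-Kähler manifold with a rank 1 obstruction map are modular}, Kyoto J. Math. 64 (2024).
\bibitem{Ml1} B.~Mladenov, \emph{Formality of differential graded algebras and complex Lagrangian submanifolds}, arXiv:2007.05498.
\bibitem{Ml2} B.~Mladenov, \emph{Differential graded categories in holomorphic symplectic geometry}, arXiv:2604.06630.
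\bibitem{Ne} A.~Neeman, \emph{Ueda theory: theorems and problems}, Mem. Amer. Math. Soc. 81 (1989).
\bibitem{PS} P.~Polesello, P.~Schapira, \emph{Stacks of quantization-deformation modules on complex symplectic manifolds}, Int. Math. Res. Not. (2004).
\bibitem{Ra} Z.~Ran, \emph{Lifting of cohomology and unobstructedness of certain holomorphic maps}, Bull. Amer. Math. Soc. 26 (1992).
\bibitem{Sa} G.~Saccà, \emph{Compactifying Lagrangian fibrations}, arXiv:2411.06505.
\bibitem{Sl} M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. 130 (1968).
\bibitem{Sw} M.~Schwald, \emph{Fujiki relations and fibrations of irreducible symplectic varieties}, Épijournal Géom. Algébrique 4 (2020).
\bibitem{Si} C.~Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).
\bibitem{Vo} C.~Voisin, \emph{Sur la stabilité des sous-variétés lagrangiennes des variétés symplectiques holomorphes}, London Math. Soc. Lecture Note Ser. 179 (1992).
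\bibitem{Wa} C.~Watts, \emph{Intrinsic characterizations of some additive functors}, Proc. Amer. Math. Soc. 11 (1960).
\bibitem{Zh} Q.~Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).
\end{thebibliography}

\end{document}
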